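\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\nE}[1]{\|#1\|_{\E}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{assum}{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Escape of rays and decay of local energy]{Exponential escape of rays with only logarithmic decay of local energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\geq5$ we construct a smooth compactly supported perturbation of the Euclidean metric of $\R^d$ for which the volume of the rays trapped during time $t$ decays exponentially, while resonances approach the real axis exponentially fast. The logarithmic rates of local energy decay, valid for arbitrary trapping, are therefore optimal for this metric, for both the Schr\"odinger and the wave equation. For the same metric, an arbitrarily small compactly supported magnetic potential opens a resonance-free strip and restores the non-trapping resolvent estimate up to a logarithm.
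\end{abstract}
\maketitle

\section{Introduction}

The idea that the time decay of waves can be read on the rays goes back to Lax and Phillips \cite{LP}. When all rays escape, local energy decays as in free space; for the Schr\"odinger equation outside an obstacle this is due to Tsutsumi \cite{T}. Without any assumption on the rays one still has a logarithmic rate, proved by Burq \cite{B} for the wave equation and by Burq and Ducomet \cite{BD} for the Schr\"odinger equation. In the absence of an obstacle their results take the following form.

Let $g$ be a smooth metric on $\R^d$, $d\geq3$, Euclidean outside a compact set. Put $P=-\Delta_g$ and consider
\begin{equation}\label{eqs}
\left\{\begin{aligned}&(i\partial_t-P)u=0,\\ &u|_{t=0}=u_0,\end{aligned}\right.
\qquad\qquad
\left\{\begin{aligned}&(\partial_t^2+P)v=0,\\ &(v,\partial_tv)|_{t=0}=(v_0,v_1).\end{aligned}\right.
\end{equation}

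\begin{theo}[Burq, Burq--Ducomet]\label{t0}
Let $k,R>0$ and $\chi\in C_0^\infty(\R^d)$. There is $C>0$ such that, for data supported in $B(0,R)$ and $t\geq2$,
\begin{equation}\label{upper}
\|\chi u(t)\|_{L^2}\leq\frac{C\|u_0\|_{H^{2k}}}{(\log t)^{2k}},\qquad
\|\chi\partial_tv(t)\|_{L^2}\leq\frac{C\|(v_0,v_1)\|_{H^{k+1}\times H^k}}{(\log t)^{k}}.
\end{equation}
\end{theo}

These rates are attained in examples where an open set of rays is trapped \cite{Ra}. Unstable trapping is known to give much better decay. A strip free of resonances at high frequency exists for hyperbolic trapped sets under a pressure condition (Ikawa \cite{Ik}, Nonnenmacher and Zworski \cite{NZ1}), and without this condition for convex co-compact hyperbolic surfaces and for planar convex obstacles (Bourgain and Dyatlov \cite{BoDy}, Vacossin \cite{V}). It also exists for symplectic normally hyperbolic trapped sets \cite{WZ,NZ2,D}. Polynomial resolvent bounds of this kind are the hypothesis $(H_N)$ from which \cite{BD} derives polynomial decay.

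All these unstable situations share one property: the volume of the rays that remain trapped during time $t$ decays exponentially. Dyatlov and Galkowski \cite{DG} studied what this property implies by itself. They obtained a power saving in the number of resonances in strips, and exponential decay up to twice the Ehrenfest time for random data. It is natural to ask whether it also gives a resonance-free strip, or at least some improvement of \eqref{upper}.

The purpose of this article is to show that it gives no improvement at all in dimension $d\geq5$. We also show that no property of the rays can decide between logarithmic and exponential decay for self-adjoint second order operators: in our example one passes from the first to the second by an arbitrarily small first order perturbation.

\section{Hypotheses and results}

Let $g$ be Euclidean outside $B(0,r_1)$. We denote by $p$ the principal symbol of $P$ and by $\varphi_t=\exp(tH_p)$ its flow. The trapped set $K\subset\{p=1\}$ is the compact set of points whose trajectory is bounded. Let $\mathcal V_R(t)$ be the Liouville measure of the set of points of $\{p=1\}$ whose trajectory stays over $B(0,R)$ during $[0,t]$.

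\begin{assum}[EE]
There is $c>0$ such that for every $R$ one has $\mathcal V_R(t)\leq C_Re^{-ct}$ for all $t\geq0$.
\end{assum}

The resolvent $R(\lambda)=(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\Ima\lambda>0$ across $\R\setminus\{0\}$, and its poles are the resonances \cite{DZ}. From now on $\chi\in C_0^\infty(\R^d;[0,1])$ is equal to $1$ on $B(0,r_1)$. Our main result is the following.

\begin{theo}\label{t1}
Let $d\geq5$. There exist a smooth metric $g$ on $\R^d$, Euclidean outside a ball $B(0,r_1)$, and $c>0$ with the following properties.
\begin{enumerate}
\item Assumption (EE) holds, and every trapped ray is exponentially unstable: $\|d\varphi_t\|\geq ce^{c|t|}$ on $K$.
\item There is a real sequence $\lambda_j=\lambda_*j+O(1)$, with $\lambda_*>0$, such that for large $j$
\begin{equation}\label{lower}
\|\chi R(\lambda_j)\chi\|_{\mathcal L(L^2)}\geq e^{c\lambda_j},
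\end{equation}
and $P$ has a resonance at distance at most $e^{-c\lambda_j}$ from $\lambda_j$.
\item Both estimates \eqref{upper} are optimal at all times. For each $k>0$ there is $c_k>0$ such that, for every $t\geq2$, some non-zero data supported in $B(0,r_1)$ satisfy
\begin{equation}\label{optimal}
\|\chi u(t)\|_{L^2}\geq\frac{c_k\|u_0\|_{H^{2k}}}{(\log t)^{2k}},\qquad
\|\chi\partial_tv(t)\|_{L^2}\geq\frac{c_k\|(v_0,v_1)\|_{H^{k+1}\times H^k}}{(\log t)^{k}}.
\end{equation}
\end{enumerate}
\end{theo}

For the second result, let $a$ be a real smooth compactly supported $1$-form. With $D=-i\partial$ and $\varrho=\sqrt{\det g}$, put
\[
P_\kappa=\frac1\varrho\sum_{i,j}(D_i-\kappa a_i)\,\varrho g^{ij}\,(D_j-\kappa a_j),\qquad \kappa\in\R.
\]
These operators are self-adjoint, $P_0=P$, and they all have the principal symbol $p$, hence the same rays. Let $R_\kappa(\lambda)$ be the continued resolvent of $P_\kappa$.

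\begin{theo}\label{t2}
For the metric of Theorem \ref{t1} there exist such a form $a$, supported in $B(0,r_1)$, and $\kappa_0>0$ with the following property. If $0<|\kappa|\leq\kappa_0$, there are $\beta,C>0$ such that $P_\kappa$ has no resonance in the region $|\Rea\lambda|\geq C$, $-\beta\leq\Ima\lambda\leq0$, and in this region
\begin{equation}\label{gap}
\|\chi R_\kappa(\lambda)\chi\|_{\mathcal L(L^2)}\leq C\,|\lambda|^{-1+C|\Ima\lambda|}\log|\lambda|.
\end{equation}
\end{theo}

\begin{rem}
Thus $P_0$ satisfies none of the hypotheses $(H_N)$ of \cite{BD}, while for small $\kappa\neq0$ the resolvent of $P_\kappa$ obeys the non-trapping bound on the real axis up to a logarithm. For odd $d$, the usual contour deformation turns \eqref{gap} into exponential decay of the local energy of waves with smooth compactly supported data. That small perturbations can displace resonances appreciably was shown, for a different geometry, in \cite{BFRZ}.
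\end{rem}

\begin{rem}
The mechanism is as follows. Trapped rays travel along a manifold fibred by tori, with hyperbolic monodromy. A ray with non-zero momentum $\eta$ along the tori sees this momentum grow exponentially, in the past or in the future, and is then expelled. The condition $\eta=0$ has measure zero for rays. For waves, $\eta$ is quantized, and the mode $\eta=0$ is an exact invariant subspace, which we confine in a well.

The geodesic flow and the spectrum of such torus bundles were studied in \cite{BT,BDV}, and concentration on invariant coisotropic submanifolds appears in Kelmer's work on quantized maps of the torus \cite{Ke}. The point here is to place this structure in $\R^d$ without creating any other trapping. The invariant manifold $\{\eta=0\}$ is hyperbolic in its normal directions, but it is coisotropic rather than symplectic, so \cite{WZ,NZ2,D} do not apply.
\end{rem}

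\begin{rem}
Our trapped set has neutral directions. Theorem \ref{t1} therefore does not settle Zworski's conjecture \cite[Conjecture 3]{Z} that uniformly hyperbolic trapping implies a resonance-free strip. We also leave open whether (EE) improves \eqref{upper} when $d\leq4$, or for the flat Laplacian outside an obstacle.
\end{rem}

\section{The metric: from a Sol manifold to Euclidean space}

\subsection{Sol manifolds in spheres}\label{s.sol}
The space Sol is $\R_x\times\R^2_\theta$ with the metric $dx^2+e^{2x}d\theta_1^2+e^{-2x}d\theta_2^2$. We recall some facts from \cite[\S4]{Sc}. Every isometry sends $(x,\theta_1,\theta_2)$ to a point of one of the forms
\begin{equation}\label{isom}
(x+c,\ \pm e^{-c}\theta_1+c_1,\ \pm e^{c}\theta_2+c_2),\qquad
(-x+c,\ \pm e^{-c}\theta_2+c_1,\ \pm e^{c}\theta_1+c_2).
\end{equation}
A closed Sol manifold is a compact quotient $N=\Gamma\backslash{\rm Sol}$ by a discrete group of isometries acting freely. The elements of $\Gamma$ of the first form with both signs $+$ make up a subgroup $\Gamma_0$ of finite index. The translations in $\theta$ belonging to $\Gamma$ form a lattice $\Lambda\subset\R^2$, and $\Gamma_0/\Lambda\simeq\Z$. Hence the finite cover $\widetilde N=\Gamma_0\backslash{\rm Sol}$ is a bundle over a circle $\R_x/L\Z$ with fibre $\T=\R^2/\Lambda$.

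After conjugating $\Gamma$ we may assume that there is $\ell>0$ such that $c\in\ell\Z$ in \eqref{isom} for all elements of $\Gamma$. Then $\cos(kx)$ is a function on $N$ for $k\in(2\pi/\ell)\Z$. If $(\xi,\eta)$ are the variables dual to $(x,\theta)$, the functions $\xi^2$ and
\[
q(x,\eta)=e^{-2x}\eta_1^2+e^{2x}\eta_2^2
\]
are well defined on $T^*N$.

We use one result from topology \cite{CH}; see also the list in \cite{BB}.

\begin{prop}[Crisp--Hillman]
There is a closed Sol manifold $N$ which embeds smoothly in $\mathbb S^4$.
\end{prop}

A closed hypersurface of $\mathbb S^4$ is two-sided. For $d\geq5$ it follows that $N\subset\mathbb S^4\subset\mathbb S^{d-1}$ has a tubular neighbourhood $N\times\{z\in\R^{d-4}:|z|<2\}$. We write $\zeta$ for the variable dual to $z$.

\subsection{Construction of the metric}
In polar coordinates, with $\sigma$ dual to $r$, we look for
\[
p=\sigma^2+G_r,
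\]
where $G_r$ is a positive definite quadratic form on the fibres of $T^*\mathbb S^{d-1}$. The Euclidean metric corresponds to $G_r=r^{-2}G_{\mathbb S}$, where $G_{\mathbb S}$ is the round form.

Let $\chi_0\in C_0^\infty(\{|z|<2\};[0,1])$ be equal to $1$ for $|z|\leq1$. For $|s|\leq1/2$ put
\[
G^0_s=\chi_0(z)\Bigl(e^{-s}\bigl(q+|\zeta|^2+|z|^2\xi^2\bigr)+(1-s^3)\xi^2\Bigr)+(1-\chi_0(z))e^{-s}G_{\mathbb S}.
\]
These forms are positive definite and $\partial_sG^0_s\leq0$. At a non-zero covector, equality holds only if $s=0$ and $z$, $\eta$, $\zeta$ vanish.

Choose $A>2$ with $A^{-2}G_{\mathbb S}\leq G^0_s\leq A^2G_{\mathbb S}$. Let $\upsilon:\R\to(-\frac12,\frac12)$ be smooth, with $\upsilon'>0$ and $\upsilon(s)=s$ for $|s|\leq\frac14$. Let $\vartheta:(0,\infty)\to[0,1]$ be smooth, non-increasing on $(0,1]$ and non-decreasing on $[1,\infty)$, with $\vartheta=0$ on $[A^{-1},A]$ and $\vartheta=1$ near $0$ and on $[r_1,\infty)$, where $r_1=2A$. Define
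\[
G^1_r=\vartheta(r)\,r^{-2}G_{\mathbb S}+(1-\vartheta(r))\,G^0_{\upsilon(r-1)}.
\]
By the choice of $A$ we have $\vartheta'(r)\bigl(r^{-2}G_{\mathbb S}-G^0_{\upsilon(r-1)}\bigr)\leq0$ for all $r$. Writing $s=r-1$ from now on, we obtain, at non-zero covectors,
\begin{equation}\label{convex}
\partial_rG^1_r\leq0,\quad\text{with equality only if}\quad s=0,\ z=0,\ \eta=0,\ \zeta=0.
\end{equation}

Finally let $\psi\in C_0^\infty((-\frac14,\frac14))$ be equal to $1$ on $[-\frac18,\frac18]$, and set
\[
p_\varepsilon=\sigma^2+G^1_r+3\varepsilon^2s\,\psi(s)\chi_0(z)\,\xi^2.
\]
For small $\varepsilon\geq0$ this is the symbol of a smooth metric on $\R^d$, Euclidean near the origin and for $r\geq r_1$. Over the region $X=N\times\{|s|<\frac18,\ |z|<1\}$ it reads
\begin{equation}\label{model}
p_\varepsilon=\sigma^2+e^{-s}(q+|\zeta|^2)+W\xi^2,\qquad W(s,z)=1+3\varepsilon^2s-s^3+e^{-s}|z|^2\geq\tfrac12.
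\end{equation}

\subsection{Escape of the rays}
Let $\U\subset T^*X$ be the open set
\[
\U=\{|s|<\tfrac1{16},\ |z|<\tfrac12,\ |\xi|>\tfrac12,\ q<1\}.
\]

\begin{lem}
For $\varepsilon$ small enough, the trapped set $K_\varepsilon$ of $p_\varepsilon$ is contained in $\U$.
\end{lem}

\begin{proof}
Suppose first that $\varepsilon=0$. Along a trajectory, $\dot r=2\sigma$ and $\dot\sigma=-\partial_rG^1_r\geq0$, so $r$ is a convex function of time. This remains true through the origin, where the metric is Euclidean. On a bounded trajectory $r$ is therefore constant, so that $\sigma=0$, $G^1_r=1$ and $\partial_rG^1_r=0$. By \eqref{convex}, $s$, $z$, $\eta$, $\zeta$ vanish and $|\xi|=1$. Thus $K_0\subset\U$.

The sets $K_\varepsilon$ lie over the ball $\{r\leq r_1\}$, and the flow depends continuously on $\varepsilon$. Every limit point of $K_\varepsilon$ as $\varepsilon\to0$ therefore belongs to $K_0$, and the lemma follows by compactness.
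\end{proof}

We fix such an $\varepsilon>0$ for the rest of the article, and take $p=p_\varepsilon$.

\begin{prop}\label{p.escape}
The flow of $p$ satisfies part (1) of Theorem \ref{t1}.
\end{prop}

\begin{proof}
Consider a trajectory which stays in $\U$ during $[-T,T]$, and lift its $N$-component to Sol. By \eqref{model}, $\eta$ is constant along it, and $\dot x=2W\xi$ has constant sign and modulus at least $\frac12$. Hence $x\leq x(0)-T/2$ at one end and $x\geq x(0)+T/2$ at the other. Since $q<1$ at both ends,
\begin{equation}\label{qsmall}
q(x(0),\eta)=e^{-2x(0)}\eta_1^2+e^{2x(0)}\eta_2^2\leq2e^{-T}.
\end{equation}
In particular $K\subset\{\eta=0\}$.

Since $\U$ is a neighbourhood of $K$, compactness gives $T_0=T_0(R)$ such that a trajectory of $\{p=1\}$ staying over $B(0,R)$ during $[0,t]$ lies in $\U$ during $[T_0,t-T_0]$. By \eqref{qsmall}, for $t\geq 2T_0$ its position at time $t/2$ belongs to
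\[
\U\cap\{p=1\}\cap\{q\leq\delta\},\qquad\delta=2e^{T_0-t/2}.
\]
This set has Liouville measure $O(\delta)$. Indeed $|\partial_\xi p|\geq\frac12$ on it, $\sigma$ and $\zeta$ are bounded, and $\{\eta:q(x,\eta)\leq\delta\}$ has area $\pi\delta$. The flow preserves the measure, so $\mathcal V_R(t)\leq C_Re^{-t/2}$.

Translations in $\theta$ commute with the lifted flow, so $d\varphi_t(\partial_{\theta_i})=\partial_{\theta_i}$. Along $K$ the lengths of $\partial_{\theta_1}$ and $\partial_{\theta_2}$ are comparable to $e^{x}$ and $e^{-x}$. This gives $\|d\varphi_t\|\geq ce^{|t|/2}$ on $K$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

\subsection{Exponentially accurate quasimodes}
By \eqref{model}, the Riemannian density on $X$ is $\varrho\,dx\,d\theta\,ds\,dz$, where $\varrho=W^{-1/2}e^{(d-2)s/2}$ depends only on $y=(s,z)$. Consequently
\begin{equation}\label{conj}
\varrho^{1/2}P\varrho^{-1/2}=D_s^2+e^{-s}\bigl(|D_z|^2+Q\bigr)+WD_x^2+V(y),\qquad Q=q(x,D_\theta),
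\end{equation}
with $V$ real and smooth. For $k=2\pi j/\ell$, $j\geq1$, this operator maps $\cos(kx)f(y)$ exactly to $\cos(kx)L_kf(y)$, where
\[
L_k=D_s^2+e^{-s}|D_z|^2+V+k^2W.
\]

The function $W$ has a non-degenerate local minimum $W_0=1-2\varepsilon^3$ at $y_0=(-\varepsilon,0)$. Choose a small ball $\omega$ centred at $y_0$ on which $W\geq W_0+2c_0|y-y_0|^2$, with $c_0>0$. Let $\lambda_j^2$ be the first Dirichlet eigenvalue of $L_k$ on $\omega$, and $f_j$ a real normalized eigenfunction. A test function concentrated at scale $k^{-1/2}$ around $y_0$ gives the upper bound in
\[
W_0k^2-C\leq\lambda_j^2\leq W_0k^2+Ck,
\]
and the lower bound is immediate. Thus $\lambda_j=\lambda_*j+O(1)$ with $\lambda_*=2\pi\sqrt{W_0}/\ell$.

Write $|\nabla f|^2=|\partial_sf|^2+e^{-s}|\partial_zf|^2$. Let $\Phi=\delta|y-y_0|^2$, with $\delta>0$ so small that $|\nabla\Phi|^2\leq c_0|y-y_0|^2$. Agmon's identity reads
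\[
\int_\omega|\nabla(e^{k\Phi}f_j)|^2+\bigl(k^2W+V-\lambda_j^2-k^2|\nabla\Phi|^2\bigr)e^{2k\Phi}f_j^2\,dy=0.
\]
The bracket is at least $c_0k^2|y-y_0|^2-Ck$. It therefore exceeds $k$ outside a region $|y-y_0|^2\leq C'/k$. In that region it is at least $-Ck$, and $e^{k\Phi}$ is bounded. We deduce
\[
\|e^{k\Phi}f_j\|_{H^1(\omega)}^2\leq Ck,
\]
so $f_j$ is exponentially small in $H^1$ outside any fixed neighbourhood of $y_0$.

Take $\chi_\omega\in C_0^\infty(\omega)$ equal to $1$ near $y_0$. Let $u_j$ be the function $\varrho^{-1/2}\cos(kx)\chi_\omega f_j$, extended by $0$ and normalized in $L^2$. The normalizing factors are bounded above and below. The only error in \eqref{conj} comes from $[L_k,\chi_\omega]f_j$. Hence, for some $c_1>0$ and all large $j$,
\begin{equation}\label{quasi}
u_j\in C_0^\infty(X),\qquad\|u_j\|_{L^2}=1,\qquad\|(P-\lambda_j^2)u_j\|_{L^2}\leq e^{-c_1\lambda_j}.
\end{equation}
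Interior elliptic estimates for $f_j$ also give
\begin{equation}\label{sob}
\|u_j\|_{H^m}\leq C_m\lambda_j^m\qquad(m\geq0).
\end{equation}

\subsection{Resolvent, resonances and local energy}
Since $u_j$ has compact support, the identity $u_j=R(\lambda)(P-\lambda^2)u_j$ extends from $\Ima\lambda>0$ to $\lambda=\lambda_j$. With \eqref{quasi} this proves \eqref{lower}.

For the resonances we use the theorem of Tang and Zworski \cite{TZ} (see also \cite[\S7.3]{DZ}). It states that if normalized functions supported in a fixed compact set satisfy \eqref{quasi} with $\lambda_j\to\infty$, then for some $c>0$ and all large $j$ there is a resonance within $e^{-c\lambda_j}$ of $\lambda_j$. This proves part (2).

Let now $t\geq2$ and $k>0$. Since $\lambda_j=\lambda_*j+O(1)$, we can choose $j$ such that \eqref{quasi} holds, $te^{-c_1\lambda_j}\leq\frac12$ and $1\leq\lambda_j\leq C\log t$. Take $u_0=u_j$ and $(v_0,v_1)=(u_j,-i\lambda_ju_j)$ in \eqref{eqs}. Duhamel's formula gives
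\[
\|u(t)-e^{-it\lambda_j^2}u_j\|_{L^2}\leq\tfrac12,\qquad
\|\partial_tv(t)+i\lambda_je^{-it\lambda_j}u_j\|_{L^2}\leq\tfrac12.
\]
As $\chi u_j=u_j$, we get $\|\chi u(t)\|_{L^2}\geq\frac12$ and $\|\chi\partial_tv(t)\|_{L^2}\geq\lambda_j/2$. Together with \eqref{sob} this is \eqref{optimal}. Part (1) is Proposition \ref{p.escape}, so Theorem \ref{t1} is proved.

\section{The case of a small magnetic potential. Proof of Theorem \ref{t2}}

The potential will couple the mode $\eta=0$ to the other Fourier modes of the torus, which the monodromy carries to high frequency. We measure this transfer with an anisotropic weight, of the kind used for Anosov maps in \cite{FRS}, corrected by a term of finite rank.

\subsection{Choice of the potential}
Let $\Lambda^*$ be the lattice of frequencies of $\T$. Its directions are dense, so we can choose $n^0\in\Lambda^*$ with $n^0_1n^0_2\neq0$ and $\log|n^0_1/n^0_2|\notin\ell\Z$. Take a real $b^0\in C_0^\infty(\R)$ with $\int b^0\neq0$, and put
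\[
b(x,\theta)\,dx=\sum_{\gamma\in\Lambda\backslash\Gamma}\gamma^*\bigl(b^0(x)\cos(n^0\cdot\theta)\,dx\bigr).
\]
The sum is locally finite in $x$ and defines a $1$-form on $N$. We set $a=\psi(s)\chi_0(z)\,b\,dx$. On the cover $\widetilde X=\widetilde N\times\{|s|<\frac18,|z|<1\}$ of $X$, the operator $\varrho^{1/2}P_\kappa\varrho^{-1/2}$ is \eqref{conj} with $D_x$ replaced by $D_x-\kappa b$.

Write $b=\sum_{n\in\Lambda^*}b_n(x)e^{in\cdot\theta}$ on $\R\times\T$. We shall use three properties:
\begin{itemize}
\item the coefficient with $n=0$ vanishes;
\item each $b_n$ has compact support, and the $n$ with $b_n\not\equiv0$ form finitely many orbits of $\Gamma_0/\Lambda$;
\item $\int_\R b_{n^0}\neq0$.
\end{itemize}
Only the last one needs a proof. By \eqref{isom} and the choice of $n^0$, an element of $\Gamma$ sending the frequency $n^0$ to $\pm n^0$ has the form $(x,\theta)\mapsto(x,\pm\theta+\theta^0)$. With the minus sign it would have a fixed point, so it belongs to $\Lambda$. Hence $b_{n^0}=b^0/2$.

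\subsection{A Lyapunov function for the transport along $x$}
Define
\[
w(x,n)=\Bigl(\frac{1+e^{-2x}n_1^2}{1+e^{2x}n_2^2}\Bigr)^{1/2}.
\]
We also write $w$ for the multiplier $w(x,D_\theta)$, and $\|f\|_x=\|wf\|_{L^2(\T)}$, where $\T$ has total mass $1$. All the constructions below are invariant under $\Gamma_0$, so estimates for $x\in[0,L]$ hold uniformly in $x\in\R$.

In particular $q(x,n)$ is bounded below by a positive constant for $n\neq0$. Hence there is $c_2>0$ such that
\begin{equation}\label{wdecay}
c_2\leq-\partial_x\log w(x,n)=\frac{e^{-2x}n_1^2}{1+e^{-2x}n_1^2}+\frac{e^{2x}n_2^2}{1+e^{2x}n_2^2}\leq2\qquad(n\neq0).
\end{equation}
We also have, using Peetre's inequality,
\begin{equation}\label{peetre}
w^{\pm1}\leq(1+q)^{1/2},\qquad w(x,n)\leq2\bigl(1+q(x,n-n')\bigr)\,w(x,n').
\end{equation}
So $w^{\pm1}bw^{\mp1}$ is bounded on $L^2(\T)$, and the same holds for the $x$-derivatives of $b$.

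\begin{prop}\label{p.lyap}
There is $\kappa_0>0$ such that for $0<|\kappa|\leq\kappa_0$ there exists a $\Gamma_0$-invariant family of self-adjoint operators $\E(x)=\mu w^2+F(x)$, $\mu>0$, with the following properties. The operator $F(x)$ is smooth in $x$ and involves only the Fourier modes with $q(x,n)\leq C$. Moreover, with $\dot\E=\partial_x\E+i\kappa[\E,b]$,
\begin{equation}\label{lyap}
C^{-1}w^2\leq\E\leq Cw^2,\qquad C^{-1}w^2\leq-\dot\E\leq Cw^2.
\end{equation}
The constant $C$ depends on $\kappa$ but not on $x$.
\end{prop}

\begin{proof}
If $f(x,\theta)$ is a smooth solution of $\partial_xf=i\kappa bf$, then $\partial_x\langle\E f,f\rangle=\langle\dot\E f,f\rangle$. Its value at a given $x$ is arbitrary, so we look for a Hermitian form which decreases along these solutions. Let $f_n$ be the Fourier coefficients of $f$, and $f_\perp=f-f_0$. A prime denotes $\partial_x$.

Let $\vartheta_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take $M$ so large that $w(x,n)\leq M$ on $\supp b_n$ for every $n$. Put
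\[
\alpha_n(x)=i\,\vartheta_0\Bigl(\frac{w(x,n)}M\Bigr)\int_x^\infty\overline{b_n},\qquad
Y=f_0+\kappa\sum_{n\neq0}\alpha_nf_n.
\]
By \eqref{wdecay} each $\alpha_n$ has compact support. The sum therefore involves only modes with $q(x,n)\leq C_M$, and $|Y-f_0|\leq C_M|\kappa|\|f_\perp\|_x$.

The function $\alpha_n'+i\overline{b_n}$ is bounded independently of $M$, and is supported where $M\leq w\leq2M$. For fixed $x$, \eqref{wdecay} shows that each orbit contains a bounded number of such $n$. Hence
\[
\Bigl|\sum_{n\neq0}(\alpha_n'+i\overline{b_n})f_n\Bigr|\leq\frac CM\|f_\perp\|_x.
\]
Now $f_0'=i\kappa\sum\overline{b_n}f_n$ and $f_n'=i\kappa b_nf_0+i\kappa(bf_\perp)_n$. Substituting, we obtain
\begin{equation}\label{Yeq}
Y'=-\kappa^2m(x)Y+J,\qquad|J|\leq|\kappa|\Bigl(\frac CM+C_M|\kappa|\Bigr)\|f_\perp\|_x,
\end{equation}
where
\[
m(x)=\sum_{n\neq0}b_n(x)\int_x^\infty\overline{b_n}.
\]
This function is $L$-periodic and independent of $M$. The group $\Gamma_0/\Lambda$ acts freely on non-zero frequencies. Unfolding each orbit, with one representative $n$ per orbit, gives
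\[
m_0:=\frac1L\int_0^L\Rea m\,dx=\frac1{2L}\sum_{\rm orbits}\Bigl|\int_\R b_n\Bigr|^2>0.
\]

Let $\phi$ be a periodic primitive of $\Rea m-m_0$. For small $\kappa$ we have $\frac12\leq e^{2\kappa^2\phi}\leq2$, and \eqref{Yeq} gives
\begin{equation}\label{d1}
\bigl(e^{2\kappa^2\phi}|Y|^2\bigr)'\leq-\frac{m_0}2\kappa^2|Y|^2+\frac2{m_0}\Bigl(\frac CM+C_M|\kappa|\Bigr)^2\|f_\perp\|_x^2.
\end{equation}
On the other hand, by \eqref{wdecay} and \eqref{peetre},
\begin{equation}\label{d2}
\begin{split}
\bigl(\|f_\perp\|_x^2\bigr)'&\leq-2c_2\|f_\perp\|_x^2+C|\kappa|\,\|f_\perp\|_x\bigl(\|f_\perp\|_x+|f_0|\bigr)\\
&\leq-c_2\|f_\perp\|_x^2+C_2\kappa^2|Y|^2
\end{split}
\end{equation}
for $\kappa$ small in terms of $M$, with $C_2$ independent of $M$.

Set $\mu=m_0/(4C_2)$ and
\[
\langle\E f,f\rangle=e^{2\kappa^2\phi}|Y|^2+\mu\|f_\perp\|_x^2.
\]
Choosing first $M$ large and then $\kappa_0$ small, we get from \eqref{d1} and \eqref{d2}
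\[
\langle\dot\E f,f\rangle\leq-\frac{m_0}4\kappa^2|Y|^2-\frac{\mu c_2}2\|f_\perp\|_x^2.
\]
Since $|Y|^2+\|f_\perp\|_x^2$ is equivalent to $\|f\|_x^2$, the lower bounds in \eqref{lyap} follow. The upper bounds follow from \eqref{wdecay} and \eqref{peetre}.
\end{proof}

\subsection{Weighted estimates near the trapped set}
We fix $\kappa$ with $0<|\kappa|\leq\kappa_0$, and use the semiclassical calculus of \cite[Appendix E]{DZ}. On $\widetilde X$ put
\[
P_h=h^2\varrho^{1/2}P_\kappa\varrho^{-1/2}=h^2\bigl(D_s^2+e^{-s}(|D_z|^2+Q)+V\bigr)+W\,\Xi^2,\qquad\Xi=h(D_x-\kappa b).
\]
Choose $\chi_1\in C_0^\infty(\{|s|<\frac18,|z|<1\};[0,1])$ equal to $1$ for $|s|\leq\frac1{16}$, $|z|\leq\frac12$. Choose $\phi_1\in C_0^\infty((\frac13,4);[0,1])$ equal to $1$ on $[\frac12,3]$. Let
\[
\mathcal S=\supp\bigl(\chi_1(y)\phi_1(\xi)\bigr)\cap\{p\leq2\}\subset T^*\widetilde X.
\]
Note that $|\xi|\leq2$ where $p\leq2$. Fix $\tau>0$ so small that the sets $\varphi_t(\mathcal S)$, $|t|\leq\tau$, stay in a compact subset of $T^*\widetilde X\cap\{\xi>\frac14\}$.

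We extend $P_h$ from a neighbourhood of the projection of this compact set to a self-adjoint elliptic operator of the same form on the product of $\widetilde N$ with a torus in $y$. The choice of extension affects what follows only by $O(h^\infty)$. For functions on this product we write $\|v\|$ for the $L^2$ norm, and $\nE v^2=\langle\E v,v\rangle$.

Translations in $x$ commute with $\Gamma_0$ and preserve the volume. Let $\rho\in C_0^\infty((-1,1))$ be real, even and equal to $1$ near $0$. For real $\phi\in C_0^\infty(\R)$ define the symmetric operator
\[
\phi^\sharp v(x,\cdot)=\frac1{2\pi}\int\widehat\phi(t)\,\rho(ht)\,v(x+ht,\cdot)\,dt.
\]
It equals $\phi(hD_x)+O(h^\infty)$ on $L^2$. We put $B=\chi_1\phi_1^\sharp$.

\begin{lem}\label{l.weight}
There is $\nu>0$ such that the following estimates hold for small $h$.
\begin{enumerate}
\item $\nE{Bv}\leq(1+Ch)\nE v$.
\item If $B_0$ is a compactly microlocalized pseudodifferential operator, then $\nE{B_0v}\leq C_0\nE v$, with $C_0$ independent of $h$.
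\item If $v$ is bounded in $L^2$ and microlocalized in $\mathcal S$, then
\[
\nE{e^{-i\tau P_h/h}v}\leq e^{-\nu\tau}\nE v+O(h^\infty).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $\E=T_0^*T_0$ and $-\dot\E=T_1^*T_1$, where
\[
T_0=(w^{-1}\E w^{-1})^{1/2}w,\qquad T_1=(-w^{-1}\dot\E w^{-1})^{1/2}w.
\]
By \eqref{lyap} the operators under the square roots are uniformly positive and bounded. By \eqref{wdecay} and \eqref{peetre} they are $C^1$ in $x$ in operator norm. Hence
\[
\|(T_i(x)-T_i(x'))f\|_{L^2(\T)}\leq C|x-x'|\,\|f\|_{x'}\qquad(|x-x'|\leq1).
\]
Inserting this in the definition of $\phi^\sharp$ gives
\begin{equation}\label{comm}
\|[T_i,\phi^\sharp]v\|\leq Ch\nE v.
\end{equation}
Since $\chi_1$ commutes with $T_0$ and $\|B\|\leq1+O(h^\infty)$, this proves (1).

For (2), use a partition of unity in $x$. The pieces of $B_0$ away from the diagonal are smoothing and $O(h^\infty)$. On a bounded interval in $x$, the weight $w(x,n)$ is equivalent to a fixed weight $w(x_0,n)$. The iterated commutators of a localized piece of $B_0$ with $D_\theta$ are bounded uniformly in $h$. Its block between the modes $n$ and $n'$ therefore has norm $O((1+|n-n'|)^{-\infty})$. Schur's test and \eqref{peetre} give (2).

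For (3), let $v_t=e^{-itP_h/h}v$, $0\leq t\leq\tau$. The operator $\E$ does not depend on $y$, the weight $w$ commutes with $Q$, and $\frac ih[\Xi,\E]=\dot\E$. Therefore
\[
\frac ih[P_h,\E]=W\bigl(\Xi\dot\E+\dot\E\Xi\bigr)+ihe^{-s}[Q,F].
\]
The last term involves only modes with $q\leq C$. It contributes $O(h)\nE{v_t}^2$, as does the term $h\kappa b$ in $\Xi$. Thus
\[
\frac d{dt}\nE{v_t}^2=-2\Rea\langle W\,T_1hD_xv_t,T_1v_t\rangle+O(h)\nE{v_t}^2+O(h^\infty).
\]
Take a real $\phi_2\in C_0^\infty(\R)$ with $\xi=\frac18+\phi_2(\xi)^2$ on $[\frac14,3]$. By the choice of $\tau$,
\[
hD_xv_t=\tfrac18v_t+\phi_2^\sharp\phi_2^\sharp v_t+O(h^\infty)
\]
in every Sobolev norm. We move $T_1$ through $\phi_2^\sharp$ by \eqref{comm}. Since $\phi_2^\sharp$ is symmetric and commutes with $W\geq\frac12$, this gives
\[
\frac d{dt}\nE{v_t}^2\leq-\frac18\|T_1v_t\|^2+Ch\nE{v_t}^2+O(h^\infty).
\]
We conclude by \eqref{lyap} and Gronwall's lemma.
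\end{proof}

\subsection{Estimate of the resolvent}
Complex conjugation exchanges $(\kappa,\lambda)$ with $(-\kappa,-\bar\lambda)$, so we may suppose $\Rea\lambda>0$. Put $h=1/\Rea\lambda$ and $E=h^2\lambda^2$, and assume $-\beta\leq\Ima\lambda\leq0$ with $\beta=\nu/4$.

Let $\widehat P_h$ be obtained from $h^2P_\kappa$ by complex scaling outside a ball containing $\supp\chi$. Then $\widehat P_h-E:H^2\to L^2$ is Fredholm of index $0$. It is invertible unless $\lambda$ is a resonance, and
\begin{equation}\label{scal}
\chi R_\kappa(\lambda)\chi=h^2\chi(\widehat P_h-E)^{-1}\chi.
\end{equation}
Let $K^{\rm out}\subset\{p=1\}$ be the closed set of points with bounded backward trajectory. These trajectories tend to $K$, locally uniformly.

Let $u\in H^2$ with $\|u\|=1$, and $f=(\widehat P_h-E)u$. We use two standard consequences of ellipticity and propagation of singularities \cite[\S6.2 and Appendix E]{DZ}, which require no assumption on $K$. If $B'$ is compactly microlocalized over the unscaled ball, then
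\begin{align}
\|B'u\|&\leq Ch^{-1}\|f\|+O(h^\infty)&&\text{if }\WF_h(B')\cap K^{\rm out}=\emptyset,\label{prop1}\\
\|u\|&\leq C\|B'u\|+Ch^{-1}\|f\|&&\text{if $B'$ is elliptic on $K$}.\label{prop2}
\end{align}

\subsubsection{Reduction to a fixed point equation}
There is a neighbourhood $\U_0\subset\U\cap\{p<2\}$ of $K$ such that the backward trajectory of every point of $\U_0\cap K^{\rm out}$ stays in $\U$. Otherwise we would find points of $K^{\rm out}\setminus\U$ whose forward trajectories come arbitrarily close to $K$. A limit of such points has a bounded trajectory and lies outside $\U$, which is impossible.

The lift of $K$ to $T^*\widetilde X$ splits as $K_+\sqcup K_-$ according to the sign of $\xi$. We treat $K_+$. The case of $K_-$ is identical after the change of variables $(x,\theta_1,\theta_2)\mapsto(-x,\theta_2,\theta_1)$, which preserves the three properties of $b$; we take for $\nu$ the smaller of the two constants.

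Let $B_0$ be compactly microlocalized in the lift of $\U_0$ intersected with $\{\xi>0\}$, equal to the identity microlocally near $K_+$, and such that $\|B_0\|\leq1+Ch$. Let $\tilde u$ be the lift of $\varrho^{1/2}u$, multiplied by a cut-off in $\widetilde X$ equal to $1$ near the projections of the sets $\varphi_t(\mathcal S)$, $|t|\leq\tau$. Put
\[
U=e^{-i\tau(P_h-E)/h},\qquad Z_l=B_0(UB)^l,\qquad v=B_0\tilde u.
\]
We claim that for every sufficiently large fixed $l_0$,
\begin{equation}\label{fixed}
v=Z_{l_0}v+r,\qquad\|r\|\leq Ch^{-1}\|f\|+O(h^\infty).
\end{equation}
Indeed, telescoping gives
\[
r=\sum_{l<l_0}Z_l(1-U)\tilde u+\sum_{l<l_0}Z_lU(1-B)\tilde u+Z_{l_0}(1-B_0)\tilde u.
\]
The first sum is estimated by Duhamel's formula, since $Z_l$ is microlocalized on the right in $\mathcal S$.

In the second sum, $Z_lU$ is microlocalized on the right in a compact subset of $\varphi_{-(l+1)\tau}(\WF_h(B_0))$. By the choice of $\U_0$, those points of this subset which lie over $K^{\rm out}$ also lie over $\U$ and have $\xi>\frac12$. Near them $B=1$ microlocally, so \eqref{prop1} applies.

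For the last term, the same points with $l+1=l_0$ are as close to $K_+$ as we wish when $l_0$ is large. Near them $B_0=1$ microlocally, and \eqref{prop1} applies again. This proves \eqref{fixed}.

\subsubsection{Iteration}
We have $|e^{i\tau E/h}|=e^{2\tau|\Ima\lambda|}\leq e^{\nu\tau/2}$. The constant $C_0$ of Lemma \ref{l.weight} does not depend on $l_0$. We may therefore fix $l_0$ so large that $C_0e^{-\nu\tau l_0/2}\leq\frac14$, and put $Z=Z_{l_0}$.

Let $J=\lceil3\log_2(1/h)\rceil$. Since $\|Z\|\leq(1+Ch)e^{2\tau l_0|\Ima\lambda|}$, we have
\begin{equation}\label{powers}
\|Z^j\|\leq Ch^{-C|\Ima\lambda|}\qquad(0\leq j\leq J).
\end{equation}
Each $Z^jv$, $j\leq J$, is thus the image under $B_0$ of a polynomially bounded function. Lemma \ref{l.weight} gives, uniformly in $j<J$,
\[
\nE{Z^{j+1}v}\leq\tfrac12\nE{Z^jv}+O(h^\infty).
\]
By \eqref{peetre}, on such functions each of the norms $\|\cdot\|$ and $\nE\cdot$ is bounded by $Ch^{-1}$ times the other, up to $O(h^\infty)$. Hence
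\[
\|Z^Jv\|\leq Ch^{-2}2^{-J}\|v\|+O(h^\infty)\leq Ch\|v\|+O(h^\infty).
\]
Iterating \eqref{fixed} gives $v=Z^Jv+\sum_{j<J}Z^jr$. With \eqref{powers} we obtain
\[
\|v\|\leq Ch^{-1-C|\Ima\lambda|}\log(1/h)\,\|f\|+O(h^\infty).
\]
We add the same estimate near $K_-$ and apply \eqref{prop2}. Since $\|u\|=1$, for small $h$ the remainder is absorbed, and
\[
\|u\|\leq Ch^{-1-C|\Ima\lambda|}\log(1/h)\,\|(\widehat P_h-E)u\|.
\]
Thus $\widehat P_h-E$ is injective, hence invertible, and $\lambda$ is not a resonance. Estimate \eqref{gap} follows from \eqref{scal}, which completes the proof of Theorem \ref{t2}.

\end{document}
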